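\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\fk}{\mathfrak k}
\newcommand{\m}{\mathbf m}
\newcommand{\var}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Aut}{\operatorname{Aut}}
\title{\bf Gibbs polystability and K\"ahler--Einstein metrics with symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove conjectures of Andreasson, Berman and Svensson on log Fano manifolds with continuous symmetries: K--polystability is equivalent to uniform Gibbs polystability, the algebraic and analytic polystability thresholds agree, and random configurations with zero moment converge to a K\"ahler--Einstein volume form. As in Lempert's proof of strong openness, integrability is decided by looking at a single slice.
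\end{abstract}

\section{Introduction}

Let $X$ be a projective manifold of dimension $n\ge1$ and $\Delta$ an effective $\mathbb Q$--divisor, such that $(X,\Delta)$ is klt and $L=-(K_X+\Delta)$ is ample. A smooth metric on $L$ with K\"ahler curvature form $\omega$ determines a measure $\mu$ on $X$, and we scale the metric so that $\mu(X)=1$. Put $dV=\omega^n/\int\omega^n$. Then $\mu=\rho\,dV$, with $\inf\rho>0$ and $\rho\in L^p$ for some $p>1$. Let $k$ run through the positive integers for which $kL$ is a line bundle. If $s_1,\dots,s_N$ is a basis of $V_k=H^0(X,kL)$, orthonormal in $L^2(dV)$, we set
\[
D(x)=|\det(s_i(x_j))|^2,\qquad x=(x_1,\dots,x_N)\in X^N,
\]
and write $\nu_x$ for the average of the unit point masses at the $x_j$. Berman [B1,B2] proposed to obtain the K\"ahler--Einstein volume form as the limit of $\nu_x$, with $x$ drawn from the normalization of $D^{-1/k}\mu^N$. When there are continuous symmetries, for instance on $\bP^n$, this measure has infinite mass. The remedy of Andreasson, Berman and Svensson [ABS] is to retain only configurations with zero moment.

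Thus, let $G\subset\Aut(X,\Delta)$ be a connected reductive group and $K$ a maximal compact subgroup, with Lie algebra $\fk$ of dimension $r$. We take the metric on $L$ to be $K$--invariant, and denote by $\m\colon X\to\fk^*$ the moment map of the natural action on $L$. Let $\cP$ be the space of probability measures on $X$ with the weak topology, and
\[
\m(\nu)=\int\m\,d\nu,\qquad \m(x)=\m(\nu_x),\qquad \cP_0=\{\nu\in\cP\colon\m(\nu)=0\}.
\]
The log canonical threshold of the determinant on the semistable locus $X^N_{ss}$ of geometric invariant theory is
\[
\gamma_k(G)=\sup\{\gamma\colon D^{-\gamma/k}\mu^N\text{ is locally finite on }X^N_{ss}\}.
\]
Its analytic counterpart involves the entropy $\Ent$ relative to $\mu$ and the pluricomplex energy $E^*$, recalled in Section 3. Let $F_\gamma=\Ent-\gamma E^*$, understood to be $+\infty$ where $\Ent$ is, and
\[
\delta(G)=\sup\{\gamma>0\colon\inf\nolimits_{\cP_0}F_\gamma>-\infty\}.
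\]

\begin{thm}\label{A}
$\lim_{k\to\infty}\gamma_k(G)=\delta(G)$.
\end{thm}

The case of main interest is when $G$ is the full identity component $\Aut_0(X,\Delta)$. The functional $F_1$, evaluated on the normalized volume form of a K\"ahler metric in $c_1(L)$, is the Mabuchi functional $\mathcal M$, and $E^*$ becomes Aubin's $I-J$. In [ABS] the analytic polystability threshold $\delta^A_{PS}$ is defined as the supremum of those $1+\var$ for which $\mathcal M-\var\inf_{g\in G}g^*(I-J)$ is bounded below. The pair $(X,\Delta)$ is called uniformly Gibbs polystable if $\liminf\gamma_k(G)>1$ and $\liminf\gamma_k(\{1\})\ge1$. Because of this last clause we allow the trivial group in Theorem \ref{A}, although our subject is continuous symmetry.

\begin{thm}\label{B}
Suppose $G=\Aut_0(X,\Delta)$ is reductive.

(a) If the Futaki character vanishes, then $\lim_k\gamma_k(G)=\delta^A_{PS}$.

(b) $(X,\Delta)$ is K--polystable if and only if it is uniformly Gibbs polystable.
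\end{thm}

To sample configurations with zero moment, let $\Sigma\subset X^N$ be the set of regular points of $\m$ at which $\m=0$, and $\sigma_k=\mu^N/d\m$ the Gelfand--Leray measure on $\Sigma$. Let $J(x)$ be the Gram determinant at $x$ of the vector fields that generate the action (see Section 4). Fix $a\ge0$ and put
\[
\Gamma_k=D^{-\gamma/k}J^a\sigma_k.
\]
The exponent $a$ accommodates the various natural ways of restricting a measure to $\Sigma$. The choice $a=0$ is conditioning, $a=1/2$ uses Riemannian area, and $a=1$ comes from the quotient $\Sigma/K$.

\begin{thm}\label{C}
Let $0<\gamma<\delta(G)$. Then $\Gamma_k$ is finite for large $k$, and for Borel sets $B\subset\cP_0$
\[
-\inf_{\operatorname{int}B}F_\gamma\le\liminf_k\frac1N\log\Gamma_k\{\nu_x\in B\}\le\limsup_k\frac1N\log\Gamma_k\{\nu_x\in B\}\le-\inf_{\overline B}F_\gamma.
\]
If $(X,\Delta)$ has a K\"ahler--Einstein metric and $G=\Aut_0(X,\Delta)$, this applies with $\gamma=1$. In that case $-N^{-1}\log\Gamma_k(\Sigma)\to\inf\mathcal M$, and under $\Gamma_k/\Gamma_k(\Sigma)$ the measures $\nu_x$ converge in probability to the unique K\"ahler--Einstein volume form in $\cP_0$.
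\end{thm}

Theorem \ref{B}(a) is Conjecture 1.2 of [ABS], and (b) is the second equivalence in their Conjecture 1.1. Theorem \ref{C} contains their Conjecture 1.6 and the large deviation principle that motivated it. The first equivalence in Conjecture 1.1 asks whether uniformity is automatic, and we do not address it.

Theorem \ref{B} was known for curves, by [ABS] and a companion paper announced there. In higher dimension [ABS] gives examples at the smallest $k$. When $\Delta=0$ it also bounds $\delta^A_{PS}$ from below by a modified threshold, computed on a set that includes slightly unstable configurations. That bound extends work of Fujita--Odaka and Berman [FO,B3] for the trivial group.

Our strategy has a parallel in Lempert's version [L] of Guan and Zhou's proof [GZ] of strong openness. There, an integral is shown to converge because its restriction to some slice is small enough. The Ohsawa--Takegoshi theorem carries information off the slice, finite generation makes this uniform, and the argument runs by induction on dimension. Here the slices are obtained by fixing $N-1$ points. One slice again controls the whole integral (Lemma \ref{slice}), and the Ohsawa--Takegoshi theorem sorts the slices according to a finite dimensional family of weights (Proposition \ref{net}).

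The constraint $\m=0$ raises three further difficulties. It has to be imposed through a different multiplier for each weight (Section 5). Nonintegrability has to be detected on the semistable locus itself, which we do by setting aside a small proportion of the points to balance the rest (Section 6). Finally, $\Sigma$ is a null set whose closure may be singular, and we reach it through the action of $G$ (Section 8).

\section{Slices of the determinant}

If $H$ is a hermitian inner product on $V_k$, we write $H(s)=H(s,s)$. Let $D_H$ be defined like $D$, but using an $H$--orthonormal basis $s_i$, and let $B_H=\sum|s_i|^2$. For $u\in C(X)$ put
\[
H_u(s)=\int|s|^2e^{-ku}dV,\qquad \cE_k(u)=-\frac1{kN}\log\det(H_u/H_0).
\]
A change of basis and Hadamard's inequality give
\begin{equation}\label{change}
D^{-\gamma/k}=e^{\gamma N\cE_k(u)}D_{H_u}^{-\gamma/k},\qquad D_H(x)\le\prod_jB_H(x_j).
\end{equation}

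As a function of $x_N$, the determinant is a section that vanishes at $x_1,\dots,x_{N-1}$. So the hypothesis of the next lemma concerns just one slice through each point.

\begin{lem}\label{slice}
Let $\lambda$ be a finite measure on $X$, $c,M>0$, and $\Omega\subset X^N$ a Borel set. Suppose that for each $x\in\Omega$ there is an $s\in V_k$ with
\[
s(x_1)=\dots=s(x_{N-1})=0,\qquad H(s)\le1,\qquad\int|s|^{-2c}d\lambda\le M.
\]
Then $\int_\Omega D_H^{-c}\,d\lambda^N\le M^N$.
\end{lem}

\begin{proof}
For $j=1,\dots,N$ let
\[
B_j(x_1,\dots,x_{j-1};y)=\sup\{|t(y)|^2\colon t\in V_k,\ H(t)\le1,\ t(x_1)=\dots=t(x_{j-1})=0\}.
\]
This is the squared distance, in the dual of $V_k$, from evaluation at $y$ to the span of the evaluations at $x_1,\dots,x_{j-1}$. By the Gram--Schmidt process, $D_H(x)=\prod_jB_j(x_1,\dots,x_{j-1};x_j)$. Let $\chi_j(x_1,\dots,x_{j-1})$ be $1$ if $\int B_j^{-c}d\lambda(y)\le M$, and $0$ otherwise.

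If $x\in\Omega$, the section $s$ competes in all $N$ suprema. Hence $B_j\ge|s|^2$ and $\chi_j=1$ for every $j$, and
\[
\int_\Omega D_H^{-c}\,d\lambda^N\le\int_{X^N}\prod_j\chi_jB_j(x_1,\dots,x_{j-1};x_j)^{-c}\,d\lambda^N.
\]
Integrate with respect to $x_N$, then $x_{N-1}$, and so on. Each step contributes a factor $\le M$.
\end{proof}

\begin{prop}\label{generic}
If $kL$ is very ample, then for $x$ in a nonempty Zariski open subset of $X^N$ the sections vanishing at $x_1,\dots,x_{N-1}$ form a line, spanned by an $s_x$ with smooth divisor.
\end{prop}

\begin{proof}
The condition is Zariski open, so it suffices to find one such $x$. Take $s$ with smooth divisor $Z$. Only multiples of $s$ vanish on $Z$, and therefore evaluations at points of $Z$ span the annihilator of $s$. Choose $x_1,\dots,x_{N-1}\in Z$ that give a basis of it.
\end{proof}

We normalize $s_x$ by $\max|s_x|=1$. Then $\varphi_x=k^{-1}\log|s_x|^2$ belongs to the class $\mathcal S$ of $\omega$--plurisubharmonic functions with maximum $0$, and $e^{-d\varphi_x}$ is integrable for $d<k$. We will classify these functions by discretizing Demailly's approximation. Below, $\|u\|=\max|u|$.

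\begin{prop}\label{net}
There is a constant $C_0$ with the following property. If $dL$ is a line bundle, $d\in\mathbb N$, there are $C=C(d)$ and finite sets $\cU_l\subset C^\infty(X)$, $l=0,1,\dots$, such that

(a) $\#\cU_l\le e^{C(l+1)}$;

(b) each $u\in\cU_l$ dominates an element of $\mathcal S$, satisfies $u\le C$ and $\|u\|+\log(1+\Lip u)\le C(l+1)$, and is $\le C-l/(2d)$ on some ball of radius $2^{-l}$;

(c) if $\varphi\in\mathcal S$ and $e^{-d\varphi}$ is integrable, then some $u\in\bigcup_l\cU_l$ satisfies
\begin{equation}\label{approx}
\varphi\le u,\qquad\int e^{d(u-\varphi)}dV\le C_0d^n.
\end{equation}
\end{prop}

\begin{proof}
We use the global form of the Ohsawa--Takegoshi theorem, see [OT] and [D, Chapter 14]. It provides an ample line bundle $A$ with a smooth metric and a constant $C_1$ as follows. For any $d$, $\varphi\in\mathcal S$ and $y\in X$, there is a $\tau\in W=H^0(X,dL+A)$ with $|\tau(y)|^2=e^{d\varphi(y)}$ and $\int|\tau|^2e^{-d\varphi}dV\le C_1$.

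Let $w=\dim W=O(d^n)$. For $\varphi$ as in (c), let $b_\varphi=\sum|\tau_i|^2$, with $\tau_i$ a basis of $W$ orthonormal in $L^2(e^{-d\varphi}dV)$. Then
\[
e^{d\varphi}\le C_1b_\varphi,\qquad\int b_\varphi e^{-d\varphi}dV=w,
\]
and $b_\varphi>0$ because $W$ has no base points. In the orthonormal basis that belongs to $\varphi=0$, the function $b_\varphi$ is a hermitian form whose matrix $T_\varphi$ satisfies $0\le T_\varphi\le I$. With $\beta=\max b_0$ it follows that
\[
b_\varphi\le\beta,\qquad\Lip b_\varphi\le C,\qquad|b_\varphi-b_\psi|\le\beta\|T_\varphi-T_\psi\|.
\]

Say that $\varphi$ has level $l$ if $2^{-l-1}\beta<\min b_\varphi\le2^{-l}\beta$. Select a maximal family of functions $\psi$ of level $l$ whose matrices are at mutual distance $\ge2^{-l-2}$. Comparing volumes, it has at most $2^{(l+4)w^2}$ members. Let $\cU_l$ consist of the corresponding functions $u=d^{-1}\log(2C_1b_\psi)$. This gives (a). So does it (b), since $\psi\le u$, and $b_\psi\le C2^{-l}$ within distance $2^{-l}$ of a minimum point of $b_\psi$.

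If $\varphi$ has level $l$, some $\psi$ in the family satisfies $b_\varphi/2\le b_\psi\le3b_\varphi/2$. Then $\varphi\le u$ and $\int e^{d(u-\varphi)}dV\le3C_1w$, which proves (c).
\end{proof}

\section{Determinants and energy}

Let $E$ be the Monge--Amp\`ere energy of bounded $\omega$--plurisubharmonic functions, normalized by $E(c)=c$ for constants. For $u\in C(X)$ let $Pu$ be the largest $\omega$--plurisubharmonic function below $u$; it is continuous. Put $\cE(u)=E(Pu)$. The energy of a measure [BBGZ] and its entropy are
\[
E^*(\nu)=\sup_{u\in C(X)}\Big(\cE(u)-\int u\,d\nu\Big),\qquad\Ent(\nu)=\sup_{f\in C(X)}\Big(\int f\,d\nu-\log\int e^fd\mu\Big).
\]

We will use three known results. First, by Skoda and Tian [T] and H\"older's inequality, there is an $\alpha>0$ such that
\begin{equation}\label{alpha}
\int e^{-\alpha\varphi}dV,\ \int e^{-\alpha\varphi}d\mu\le C,\qquad\varphi\in\mathcal S.
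\end{equation}
This implies $\alpha E^*\le\Ent+C$, so $\delta(G)>0$. Second, by Berman and Boucksom [BB],
\begin{equation}\label{BB}
\cE_k(u)\to\cE(u),\qquad u\in C(X).
\end{equation}
Third, K. Zhang [Z] deduced from Berndtsson's positivity theorem that, given $\var\in(0,1)$, for all large $k$
\begin{equation}\label{Zhang}
\cE_k((1-\var)\varphi)\ge E(\varphi)\quad\text{for all smooth K\"ahler potentials }\varphi\in\mathcal S.
\end{equation}

Also, the mean value inequality on balls of radius $1/(k(1+\Lip u))$ gives
\begin{equation}\label{mean}
H_u(s)\le\max|s|^2e^{-ku}\le C\big(k(1+\Lip u)\big)^{2n}H_u(s).
\end{equation}
In particular, orthonormalizing in $L^2(\mu)$ instead of $L^2(dV)$ would change $D^{-\gamma/k}$ only by a constant factor $e^{o(N)}$.

We need one inequality in \eqref{BB} to hold uniformly. The argument is modeled on Blum and Jonsson's treatment of filtrations [BJ].

\begin{prop}\label{uniform}
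Given $\var>0$, for all large $k$ and all Lipschitz functions $u$
\[
\cE_k(u)\le\cE(u)+\var\big(1+\|u\|+\log(1+\Lip u)\big).
\]
\end{prop}

\begin{proof}
Fix local algebraic coordinates $z$ at a point, and trivialize the bundles $kL$ there compatibly. Let $\Theta_k$ be the set of those $b\in\bR^n$ for which some $s\in V_k$ has the form $z^{kb}+{}$lexicographically higher terms. It has $N$ elements, and the normalized counting measures on $\Theta_k$ converge to normalized Lebesgue measure on a convex body $\Theta$, the Okounkov body [LM]. For $b\in\Theta_k$ let
\[
g_k^u(b)=-\frac1k\log\inf\{\max|s|^2e^{-ku}\colon s=z^{kb}+\text{higher terms}\}.
\]
By Witt Nystr\"om [W], there is a finite concave function $g^u$ on $\operatorname{int}\Theta$ such that $g_k^u(b_k)\to g^u(b)$ whenever $b_k\to b\in\operatorname{int}\Theta$. Taking powers of sections shows that $g_k^u\le g^u$ in $\operatorname{int}\Theta$. Clearly $|g_k^u-g_k^0|\le\|u\|$.

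Orthogonalize along the flag defined by leading terms. Together with \eqref{mean} this gives
\[
\cE_k(u)=\frac1N\sum_{b\in\Theta_k}(g_k^u-g_k^0)(b)+O\Big(\frac{\log(2k(1+\Lip u))}k\Big).
\]
By \eqref{BB}, therefore, $\cE(u)$ is the mean of $g^u-g^0$ over $\Theta$.

Choose a convex body $\Theta'\subset\operatorname{int}\Theta$ whose complement in $\Theta$ has relative volume $<\var/8$. For large $k$, points outside $\Theta'$ contribute at most $\var\|u\|/4$ to the average over $\Theta_k$, and likewise to the mean over $\Theta$. On $\Theta'$ we have $g_k^u-g_k^0\le g^u-g^0+o(1)$, uniformly in $u$. Finally, the concave functions $g^u/(1+\|u\|)$ are uniformly bounded near $\Theta'$, so they form a relatively compact subset of $C(\Theta')$. On such a subset the counting measures converge uniformly, and the estimate follows.
\end{proof}

\begin{prop}\label{deep}
There are $\kappa,C>0$, depending on $d$, such that $\cE(u)\le C-\kappa l$ for $u\in\cU_l$.
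\end{prop}

\begin{proof}
Let $v=u-\max u\le u$, and fix a very ample $k_1L$. Shrink the ball in Proposition \ref{net}(b) by a fixed factor. We obtain a ball $B$ of volume $|B|\ge e^{-2nl-C}$ and a section $t\in V_{k_1}$ with $|t|\le1$, such that $v\le C-l/(2d)$ and $|t|\ge1/C$ on $B$.

Let $\theta=\min(1/2,\alpha/(8nd))$, and write $k=jk_1+k'$ with $j\in\mathbb N$ and $k'=\theta k+O(1)$. If $s'\in V_{k'}$ and $\max|s'|=1$, Jensen's inequality and \eqref{alpha} give
\[
\frac1{|B|}\int_B|s'|^2dV\ge\Big(\frac1{|B|}\int_B|s'|^{-2\alpha/k'}dV\Big)^{-k'/\alpha}\ge(|B|/C)^{k'/\alpha}.
\]
Thus $s=t^js'$ satisfies $H_0(s)\le1$ and $k^{-1}\log H_v(s)\ge l/(4d)-C-o(1)$ as $k\to\infty$. The subspace $t^jV_{k'}$ has dimension $(\theta^n+o(1))N$, and $H_v\ge H_0$ on all of $V_k$. By the minimax principle and \eqref{BB}, $\cE(v)\le-\theta^n(l/(4d)-C)$. Since $\cE(u)=\cE(v)+\max u$, the claim follows.
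\end{proof}

\section{The moment map}

Identify $\fk^*$ with $\fk$ by an invariant inner product. An element $g\in G$ pulls back the metric of $L$ to $e^{-\psi_g}$ times itself, so that $g^*\omega=\omega+dd^c\psi_g$ and $g^*\mu=e^{-\psi_g}\mu$. We normalize $\m$ by
\[
\langle\xi,\m\rangle=\frac d{dt}\Big|_{t=0}\psi_{\exp(it\xi)},\qquad\xi\in\fk.
\]
Let $Q(y)$ be the hermitian Gram matrix at $y\in X$ of the holomorphic vector fields given by an orthonormal basis of $\fk$. Put $Q(\nu)=\int Q\,d\nu$ and $J(x)=\det Q(\nu_x)$. If $\nu$ is absolutely continuous, then $Q(\nu)>0$.

The following facts are standard, see [K,S].

\begin{itemize}
\item With $Q$ suitably scaled, the derivative of $\xi\mapsto\m(\exp(i\xi)\nu)$ at $0$ is $\operatorname{Re}Q(\nu)$. Hence $\langle\xi,\m(\exp(it\xi)\nu)\rangle$ is a nondecreasing function of $t$.
\item By equivariance, $\operatorname{Im}Q(\nu)=0$ when $\m(\nu)=0$. Hence $\Sigma=\{\m=0,\ J>0\}$.
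\item A point of $X^N$ is semistable if and only if the closure of its orbit meets $\{\m=0\}$.
\end{itemize}

Differentiating $\int e^{-\psi_g}d\mu=1$ shows that $\m(\mu)=0$. Since $\langle\xi,\m\rangle$ is nonconstant for $\xi\ne0$, it follows that with some $c_0>0$
\begin{equation}\label{proper}
\log\int e^{\langle\xi,\m\rangle}d\mu\ge\max(0,\,c_0|\xi|-C).
\end{equation}
So for $u\in C(X)$ the minimum
\[
R_\gamma(u)=\min_{\xi\in\fk}\log\int e^{-\gamma u+\langle\xi,\m\rangle}d\mu
\]
is attained. At the minimizing $\xi$ we have
\begin{equation}\label{tilt}
e^{-\gamma u+\langle\xi,\m\rangle-R_\gamma(u)}\mu\in\cP_0,\qquad c_0|\xi|\le R_\gamma(u)+\gamma\max u+C,
\end{equation}
and $-\gamma\max u\le R_\gamma(u)\le\gamma\|u\|$.

\begin{lem}\label{dual}
(a) For $\gamma>0$,
\[
-\inf_{\cP_0}F_\gamma=\sup_{u\in C(X)}\big(R_\gamma(u)+\gamma\cE(u)\big).
\]
The supremum may be restricted to smooth K\"ahler potentials in $\mathcal S$.

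(b) If $0<\gamma_1<\gamma_2$, there are $\theta\in(0,\gamma_1/\gamma_2)$ and $C$ such that
\[
\log\int e^{-\gamma_1u+\theta\langle\xi,\m\rangle}d\mu\le\theta\log\int e^{-\gamma_2u+\langle\xi,\m\rangle}d\mu+C
\]
for all $\xi$ and all $u\in C(X)$ that dominate an element of $\mathcal S$.
\end{lem}

\begin{proof}
(a) For $\nu\in\cP_0$ we have $-\Ent(\nu)-\gamma\int u\,d\nu\le R_\gamma(u)$, with equality for the measure in \eqref{tilt}. Add $\gamma\cE(u)$ and take suprema over $u$ and $\nu$. The expression $R_\gamma(u)+\gamma\cE(u)$ does not decrease if $u$ is replaced by $Pu$. It is unchanged by adding constants and is continuous in $\|\ \|$. As $Pu$ is a uniform limit of smooth K\"ahler potentials, the last claim follows.

(b) Let $\alpha'=\min(\alpha,\gamma_1/2)$ and define $\theta$ by $\gamma_1=\theta\gamma_2+(1-\theta)\alpha'$. Apply H\"older's inequality and \eqref{alpha}.
\end{proof}

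\begin{lem}\label{center}
Let $\nu\in\cP_0$ be absolutely continuous and $\eta>0$. There are $c>0$ and a neighborhood $O\subset\cP$ of $\nu$ such that, if $\nu'\in O$ and $|b|\le c$, then $\m(\exp(i\xi)\nu')=b$ for some $\xi$ with $|\xi|\le\eta$.
\end{lem}

\begin{proof}
Since $Q(\nu)>0$, monotonicity gives $\langle\xi,\m(\exp(i\xi)\nu)\rangle\ge2c\eta$ on the sphere $|\xi|=\eta$, with some $c>0$. For $\nu'$ close to $\nu$, the continuous vector field $\xi\mapsto\m(\exp(i\xi)\nu')-b$ therefore points outward along this sphere. By Brouwer's theorem it has a zero inside.
\end{proof}

\section{Integrals near the zero level}

For $O\subset\cP$ write $Z_k(\gamma,O)=\int_{\{\nu_x\in O\}}D^{-\gamma/k}d\mu^N$.

\begin{prop}\label{main}
Let $0<\gamma<\delta(G)$.

(a) There are $\eta,C>0$ such that $Z_k(\gamma,\{|\m|\le\eta\})\le e^{CN}$ for large $k$.

(b) If $\nu\in\cP_0$ and $O$ ranges over its neighborhoods, then
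\[
\inf_O\limsup_k\frac1N\log Z_k(\gamma,O)\le-F_\gamma(\nu).
\]

(c) For each neighborhood $O$ of $\nu$, $\liminf_kN^{-1}\log Z_k(\gamma,O)\ge-F_\gamma(\nu)$.
\end{prop}

\begin{proof}
Let $p',q'$ denote the exponents conjugate to $p,q$. Fix $\var>0$. Take any $q>1$ so close to $1$ that $\gamma q<\delta(G)$ and $\|\rho\|_{L^p}^{1/q'}\le e^\var$. Then take $d\ge\gamma p'q'$ so large that $(C_0d^n)^{\gamma/d}\le e^\var$, and let $\cU_l$ be as in Proposition \ref{net}. The constants below may depend on these choices, but not on $k$, $l$ or $u$.

For $u\in\bigcup_l\cU_l$ let $\Omega_u$ be the set of those $x$ as in Proposition \ref{generic} for which $\varphi_x$ satisfies \eqref{approx}. When $k$ is large, these Borel sets cover $X^N$ up to a null set. If $x\in\Omega_u$, then $H_u(s_x)\le1$. Moreover, for $h\in C(X)$ two applications of H\"older's inequality give
\begin{align*}
\int e^{-\gamma\varphi_x+h/q}d\mu&\le\Big(\int e^{h-\gamma qu}d\mu\Big)^{1/q}\Big(\int e^{\gamma q'(u-\varphi_x)}\rho\,dV\Big)^{1/q'}\\
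&\le e^{2\var}\Big(\int e^{h-\gamma qu}d\mu\Big)^{1/q}.
\end{align*}
Apply Lemma \ref{slice} with $H=H_u$, $\lambda=e^{h/q}\mu$ and $c=\gamma/k$. In view of \eqref{change},
\begin{equation}\label{key}
\frac1N\log\int_{\Omega_u}D^{-\gamma/k}e^{\sum h(x_j)/q}d\mu^N\le2\var+\gamma\cE_k(u)+\frac1q\log\int e^{h-\gamma qu}d\mu.
\end{equation}

We first choose $h$ to exploit the constraint. Fix $\gamma'\in(\gamma q,\delta(G))$, and let $\theta<\gamma q/\gamma'$ be given by Lemma \ref{dual}(b). For $u\in\cU_l$, let $\xi$ be the minimizer for $R_{\gamma'}(u)$ and put $h=\theta\langle\xi,\m\rangle$. By Lemma \ref{dual},
\[
\log\int e^{h-\gamma qu}d\mu\le\theta R_{\gamma'}(u)+C\le-\theta\gamma'\cE(u)+C.
\]
By \eqref{tilt}, $|\xi|\le C(l+1)$, so that $\sum h(x_j)\ge-CN\eta(l+1)$ where $|\m(x)|\le\eta$. Hence \eqref{key} yields
\[
\frac1N\log\int_{\Omega_u\cap\{|\m|\le\eta\}}D^{-\gamma/k}d\mu^N\le\gamma\big(\cE_k(u)-\cE(u)\big)+\Big(\gamma-\frac{\theta\gamma'}q\Big)\cE(u)+C\eta(l+1)+C.
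\]

The coefficient $\gamma-\theta\gamma'/q$ is positive. By Proposition \ref{deep}, the second term is thus $\le C-3\kappa'l$ with some $\kappa'>0$. Fix $\eta$ so small that the third term is $\le\kappa'(l+1)$. By Propositions \ref{uniform} and \ref{net}(b), the first term is also $\le\kappa'(l+1)$ for large $k$, uniformly in $l$ and $u$. The right hand side is then $\le C-\kappa'l$. Since $\#\cU_l\le e^{C(l+1)}$, for large $k$ and every $l_0\ge0$
\begin{equation}\label{tail}
\sum_{l\ge l_0}\sum_{u\in\cU_l}\int_{\Omega_u\cap\{|\m|\le\eta\}}D^{-\gamma/k}d\mu^N\le e^{N(C-\kappa'l_0/2)}.
\end{equation}
With $l_0=0$ this proves (a).

For (b), fix $l_0$ and $f\in C(X)$. To each of the finitely many $u$ in $\bigcup_{l<l_0}\cU_l$ we apply \eqref{key} with $h=f+\gamma qu$. Choose a neighborhood $O\subset\{|\m|<\eta\}$ of $\nu$ on which the integrals of these $h$ differ from $\int h\,d\nu$ by less than $\var$. By \eqref{BB} and \eqref{tail}, $\limsup N^{-1}\log Z_k(\gamma,O)$ is at most the larger of $C-\kappa'l_0/2$ and
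\[
3\var+\gamma\max_u\Big(\cE(u)-\int u\,d\nu\Big)-\frac1q\Big(\int f\,d\nu-\log\int e^fd\mu\Big).
\]
Optimize over $f$, then let $l_0\to\infty$. The infimum in (b) turns out to be $-\infty$ if $\Ent(\nu)=\infty$, and at most $3\var+\gamma E^*(\nu)-\Ent(\nu)/q$ otherwise. Letting $q\to1$ and $\var\to0$ proves (b).

Part (c) is the familiar direction. For Lipschitz $u$, \eqref{change} and \eqref{mean} give
\[
D^{-\gamma/k}(x)\ge\exp\Big(\gamma N\cE_k(u)-\gamma\sum u(x_j)-o(N)\Big).
\]
By Sanov's theorem and \eqref{BB}, the lower limit is $\ge-\Ent(\nu)+\gamma(\cE(u)-\int u\,d\nu)$. Now take the supremum over $u$.
\end{proof}

\section{The proof of Theorem 1.1}

If $\gamma<\delta(G)$ and $k$ is large, then by Proposition \ref{main}(a) the measure $D^{-\gamma/k}\mu^N$ is finite on $\{|\m|<\eta\}$. Every semistable orbit meets this open set, and local finiteness is a $G$--invariant property. Therefore $\liminf\gamma_k(G)\ge\delta(G)$.

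For the converse, let $\gamma>\delta(G)$. The compact set $\{\m=0\}$ lies in $X^N_{ss}$. So it suffices to show that, for large $k$, every open neighborhood $U$ of this set satisfies
\begin{equation}\label{diverge}
\int_UD^{-\gamma/k}d\mu^N=\infty.
\end{equation}
As in [B3,ABS] we use Hadamard's inequality and \eqref{Zhang}. The additional difficulty is that $U$ may be arbitrarily thin.

Fix $\delta(G)<\gamma_1<\gamma_2<\gamma$, and let $\theta<\gamma_1/\gamma_2$ be as in Lemma \ref{dual}(b). Let $c_1$ be the constant $c$ of Lemma \ref{center} for $\nu=\mu$ and $\eta=1$, and put $C_2=2(1+c_1/c_0)$. Choose $\var\in(0,1)$ so small that
\begin{equation}\label{eps}
\gamma_2<(1-\var)\gamma,\qquad(1-C_2\var)(1-\var)\ge\theta\gamma_2/\gamma_1.
\end{equation}
Split $N=N'+N''$ with $N''=\lceil\var N\rceil$. How large $k$ must be will depend only on the choices just made. We denote by $C_k$ constants that may depend on $k$ and $U$, but not on the potential $\varphi$ below.

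For large $k$ there are points $y\in X^{N''}$ with $\nu_y$ as close to $\mu$ as we like. By Lemma \ref{center}, every vector of length $\le c_1N''$ is then a sum $\sum_{j=1}^{N''}\m(y_j)$. Consequently each $x'$ in the compact set
\[
\mathcal A=\Big\{x'\in X^{N'}\colon\Big|\sum\m(x_j)\Big|\le c_1N''\Big\}
\]
can be completed to a point $(x',y)$ of zero moment. The function $x'\mapsto\mu^{N''}\{y\colon(x',y)\in U\}$ is thus positive on $\mathcal A$. Being lower semicontinuous, it is $\ge1/C_k$ there. On the other hand, Chebyshev's inequality gives $\nu^{N'}(\mathcal A)\ge1/2$ for all $\nu\in\cP_0$, once $k$ is large.

Now let $\varphi\in\mathcal S$ be a smooth K\"ahler potential, and put
\[
v=(1-\var)\varphi,\qquad u=\frac1k\log B_{H_v}.
\]
Since $H_v\ge H_0$, we have $u\le C_k$. Let $R=R_\gamma(u)\ge-C_k$, and let $\xi$ and $\nu\in\cP_0$ be the vector and the measure in \eqref{tilt}. Thus $c_0|\xi|\le R+C_k$. By \eqref{change} and \eqref{Zhang},
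\begin{align*}
\int_UD^{-\gamma/k}d\mu^N&\ge e^{\gamma NE(\varphi)}\int_Ue^{-\gamma\sum u(x_j)}d\mu^N\\
&\ge C_k^{-1}e^{\gamma NE(\varphi)}\int_{\mathcal A}e^{N'R-\langle\xi,\sum\m(x_j)\rangle}d\nu^{N'}\\
&\ge C_k^{-1}\exp\big(\gamma NE(\varphi)+N'R-c_1N''|\xi|\big).
\end{align*}
As $N''\le2\var N$, we obtain
\begin{equation}\label{lower}
\frac1N\log\int_UD^{-\gamma/k}d\mu^N\ge\gamma E(\varphi)+(1-C_2\var)R-C_k.
\end{equation}

It remains to compare $R$ with $R_{\gamma_1}(\varphi)$. Let $t=\gamma_2/((1-\var)\gamma)<1$, so that $\gamma_2\varphi=t\gamma v$. By H\"older's inequality,
\[
\int e^{-\gamma_2\varphi+t\langle\xi,\m\rangle}d\mu\le e^{tR}\Big(\int e^{t\gamma(u-v)/(1-t)}\rho\,dV\Big)^{1-t}.
\]
Since $\int e^{k(u-v)}dV=N$, the last integral is $\le C_k$ as soon as $k\ge p't\gamma/(1-t)$. Hence $R_{\gamma_2}(\varphi)\le tR+C_k$, and by Lemma \ref{dual}(b)
\[
0\le R_{\gamma_1}(\varphi)\le\theta tR+C_k.
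\]
Substituting this in \eqref{lower} and using \eqref{eps},
\[
\frac1N\log\int_UD^{-\gamma/k}d\mu^N\ge\frac\gamma{\gamma_1}\big(R_{\gamma_1}(\varphi)+\gamma_1E(\varphi)\big)-C_k.
\]
Because $\gamma_1>\delta(G)$, Lemma \ref{dual}(a) shows that the right hand side is unbounded as $\varphi$ varies. This proves \eqref{diverge}, and with it the theorem.\qed

\section{The proof of Theorem 1.2}

Here $G=\Aut_0(X,\Delta)$. We rely on the following known results.

\begin{itemize}
\item K--polystability, the existence of a K\"ahler--Einstein metric, and the inequality $\delta^A_{PS}>1$ are equivalent. See [ABS, Section 1], which draws on [DR] and the solution of the Yau--Tian--Donaldson conjecture [CDS,LXZ].
\item If a K\"ahler--Einstein metric exists, then $G$ is reductive, the Futaki character vanishes, and the minimizers of $F_1$ on $\cP$ are the K\"ahler--Einstein volume forms [BBEGZ]. Exactly one of them lies in $\cP_0$ [ABS].
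\item If the Futaki character vanishes, then along the $G$--orbit of a smooth volume form $E^*$ attains its infimum, and does so where the moment is zero [ABS].
\end{itemize}

From the definitions, for $\nu$ of finite entropy,
\begin{equation}\label{transform}
\Ent(g\nu)=\Ent(\nu)+\int\psi_g\,d\nu,\qquad E^*(g\nu)=E^*(\nu)+\int\psi_g\,d\nu-E(\psi_g).
\end{equation}
The map $g\mapsto E(\psi_g)$ is a homomorphism to $\bR$, and it is trivial exactly when the Futaki character vanishes.

(a) By Theorem \ref{A} we have to identify $\delta(G)$ with $\delta^A_{PS}$. This is the thermodynamic description of $\delta^A_{PS}$ in [ABS], whose reason we recall. By \eqref{transform}, $F_1$ is $G$--invariant. So, for $\var>-1$, the functional $\mathcal M-\var\inf_gg^*(I-J)$ is bounded below if and only if $F_{1+\var}$ is bounded below on the smooth positive volume forms in $\cP_0$.

Such a bound extends to all of $\cP_0$. Indeed, a $\nu\in\cP_0$ of finite entropy is a limit of smooth positive volume forms whose entropies converge to $\Ent(\nu)$. By Lemma \ref{center} and \eqref{transform}, we can move these into $\cP_0$ by elements $g\to1$ while retaining this property. Since $E^*$ is lower semicontinuous, the bound passes to $\nu$.

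(b) If $(X,\Delta)$ is K--polystable, then $\lim\gamma_k(G)=\delta^A_{PS}>1$ by (a). Also $F_1$ is bounded below on $\cP$, whence $\lim\gamma_k(\{1\})=\delta(\{1\})\ge1$.

Conversely, suppose $(X,\Delta)$ is uniformly Gibbs polystable. By Theorem \ref{A}, $F_\gamma$ is bounded below on $\cP$ for each $\gamma\in(0,1)$. For $g=\exp(it\xi)$, \eqref{transform} gives
\[
F_\gamma(g\mu)\le F_\gamma(\mu)+(1-\gamma)C|t|+\gamma tE(\psi_{\exp(i\xi)}),\qquad t\in\bR,
\]
with $C=\max|\langle\xi,\m\rangle|$. Hence $\gamma|E(\psi_{\exp(i\xi)})|\le(1-\gamma)C$. Letting $\gamma\to1$, we see that the Futaki character vanishes. Now (a) gives $\delta^A_{PS}>1$, and so $(X,\Delta)$ is K--polystable.\qed

\section{The proof of Theorem 1.3}

We compare $\Sigma$ with its neighborhoods by a version of the Faddeev--Popov formula.

\begin{lem}\label{FP}
The map $\Phi(\xi,x)=\exp(i\xi)x$ is a diffeomorphism of $\fk\times\Sigma$ onto an open subset of $X^N$, and
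\[
\Phi^*\mu^N=j(\xi)\,e^{-\sum\psi_{\exp(i\xi)}(x_j)}J(x)\,d\xi\,d\sigma_k(x),
\]
with a continuous function $j>0$ that does not depend on $k$.
\end{lem}

\begin{proof}
Suppose $\Phi(\xi,x)=\Phi(\xi',x')$, and write $\exp(-i\xi')\exp(i\xi)=g\exp(i\zeta)$ with $g\in K$, $\zeta\in\fk$. The nondecreasing function $\langle\zeta,\m(\exp(it\zeta)x)\rangle$ vanishes at $t=0$ and $t=1$. Since $Q(\nu_x)>0$, this forces $\zeta=0$. Uniqueness of the polar decomposition now gives $\xi=\xi'$ and $x=x'$.

At $\xi=0$ the derivative of $\m\circ\Phi$ in $\xi$ is $Q(\nu_x)$, so the formula holds there with $j(0)=1$. At a general $\xi$, the derivative of $\exp(-i\xi)\exp(i(\xi+\zeta))$ at $\zeta=0$ has the form $iA_\xi+A'_\xi$, with $A_\xi,A'_\xi\in\operatorname{End}\fk$ and $A_\xi$ invertible. The directions coming from $A'_\xi$ are tangent to $\Sigma$. The formula therefore holds with $j(\xi)=|\det A_\xi|$, in view of $g^*\mu=e^{-\psi_g}\mu$.
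\end{proof}

For $|\xi|\le1$, the element $g=\exp(i\xi)$ changes the metric of $L$, the K\"ahler metric and $dV$ by factors $e^{O(|\xi|)}$. Hence, uniformly in $k$ and $x$,
\begin{equation}\label{quasi}
D^{-\gamma/k}(gx)=e^{O(N|\xi|)}D^{-\gamma/k}(x),\qquad C^{-1}J(x)\le J(gx)\le CJ(x).
\end{equation}
The next result takes care of the singular points of the zero level.

\begin{lem}\label{gram}
Given $b>0$, we have $\int J^{-b}d\mu^N\le CN^{rb}$ for large $N$.
\end{lem}

\begin{proof}
We may assume $r>0$. Let $J_0(y)=\det\sum_{j=1}^rQ(y_j)$ for $y\in X^r$. This function is not identically zero, because $G$ acts faithfully. Locally it is comparable to a sum of squared moduli of holomorphic functions. Therefore $J_0^{-c}$ is $\mu^r$--integrable for some $c>0$.

Take an integer $t\ge b/c$, and form $t$ disjoint blocks $y^1,\dots,y^t$ of $r$ points each from the $x_j$. Then $N^rJ(x)\ge\prod_iJ_0(y^i)^{1/t}$, and the claim follows by Fubini's theorem.
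\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $q>1$ with $\gamma q<\delta(G)$. For a Borel set $S\subset\Sigma$ let $S'=\Phi(\{|\xi|\le1/N\}\times S)$. Since $J$ is bounded above, Lemma \ref{FP} and \eqref{quasi}, followed by H\"older's inequality and Lemma \ref{gram}, give
\[
\Gamma_k(S)\le CN^r\int_{S'}D^{-\gamma/k}J^{-1}d\mu^N\le CN^{2r}\Big(\int_{S'}D^{-\gamma q/k}d\mu^N\Big)^{1/q}.
\]
On $S'$ we have $|\m|\le C/N$, so $\Gamma_k$ is finite for large $k$ by Proposition \ref{main}(a). In passing from $S$ to $S'$, the measures $\nu_x$ move by a distance that tends to $0$ uniformly. Hence Proposition \ref{main}(b) shows that for $\nu\in\cP_0$
\[
\inf_{O\ni\nu}\limsup_k\frac1N\log\Gamma_k\{\nu_x\in O\}\le-\frac1qF_{\gamma q}(\nu).
\]
As $q\to1$, the right hand side tends to $-F_\gamma(\nu)$.

For the opposite bound, let $\nu\in\cP_0$ have finite entropy. Let $O$ be a neighborhood of $\nu$, so small that $\det Q$ has a positive lower bound on it. If $\eta>0$ is small, Lemma \ref{center} provides a smaller neighborhood $O'$ such that every $x$ with $\nu_x\in O'$ equals $\Phi(\xi,x')$, with $|\xi|\le\eta$, $x'\in\Sigma$ and $\nu_{x'}\in O$. By Lemma \ref{FP} and \eqref{quasi},
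\[
Z_k(\gamma,O')\le Ce^{CN\eta}\,\Gamma_k\{\nu_x\in O\},
\]
with $C$ independent of $\eta$. Apply Proposition \ref{main}(c) and let $\eta\to0$, to obtain
\[
\liminf_k\frac1N\log\Gamma_k\{\nu_x\in O\}\ge-F_\gamma(\nu).
\]

Since $\cP_0$ is compact, the two local bounds imply the inequalities of the theorem, and also that $F_\gamma$ is lower semicontinuous on $\cP_0$. See [DZ, Theorem 4.1.11].

Finally, suppose there is a K\"ahler--Einstein metric and $G=\Aut_0(X,\Delta)$. By Section 7, $\delta(G)>1$, and $F_1$ has a unique minimizer on $\cP_0$. This minimizer is a K\"ahler--Einstein volume form, and the minimum is $\inf\mathcal M$. Taking $B=\cP_0$ gives the limit of $N^{-1}\log\Gamma_k(\Sigma)$. Taking for $B$ the complement of a neighborhood of the minimizer gives convergence in probability, at an exponential rate.
\end{proof}

For example, take $X=\bP^n$, $\Delta=0$, and $G$ the projective linear group. Then $D^{-1/k}\mu^N$ has infinite mass for every $k$. Yet for large $k$ its restriction to the configurations with vanishing moment is finite, and these configurations equidistribute with respect to the Fubini--Study volume.

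We close with a question. On $\bP^1$ one has $\gamma_k(G)=(N-1)/\lfloor N/2\rfloor$ for $N>3$, by [ABS]. Is $\gamma_k(G)-\delta(G)=O(1/k)$ in general? Our proof gives no rate, since Proposition \ref{uniform} rests on compactness.

\begin{thebibliography}{BBEGZ}
\bibitem[ABS]{ABS} R. Andreasson, R. J. Berman, L. Svensson, Gibbs polystability of Fano manifolds, stability thresholds and symmetry breaking, arXiv:2511.16173.
\bibitem[B1]{B1} R. J. Berman, K\"ahler--Einstein metrics, canonical random point processes and birational geometry, arXiv:1307.3634.
\bibitem[B2]{B2} R. J. Berman, K\"ahler--Einstein metrics and Archimedean zeta functions, arXiv:2112.04791.
\bibitem[B3]{B3} R. J. Berman, The probabilistic vs the quantization approach to K\"ahler--Einstein geometry, Comm. Math. Phys. 405 (2024).
\bibitem[BB]{BB} R. J. Berman, S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, Invent. Math. 181 (2010), 337--394.
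\bibitem[BBEGZ]{BBEGZ} R. J. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019), 27--89.
\bibitem[BBGZ]{BBGZ} R. J. Berman, S. Boucksom, V. Guedj, A. Zeriahi, A variational approach to complex Monge--Amp\`ere equations, Publ. Math. IH\'ES 117 (2013), 179--245.
\bibitem[BJ]{BJ} H. Blum, M. Jonsson, Thresholds, valuations, and K--stability, Adv. Math. 365 (2020), 107062.
\bibitem[CDS]{CDS} X. Chen, S. Donaldson, S. Sun, K\"ahler--Einstein metrics on Fano manifolds I--III, J. Amer. Math. Soc. 28 (2015), 183--278.
\bibitem[D]{D} J.-P. Demailly, Analytic methods in algebraic geometry, International Press, 2012.
\bibitem[DR]{DR} T. Darvas, Y. A. Rubinstein, Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics, J. Amer. Math. Soc. 30 (2017), 347--387.
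\bibitem[DZ]{DZ} A. Dembo, O. Zeitouni, Large deviations techniques and applications, 2nd ed., Springer, 1998.
\bibitem[FO]{FO} K. Fujita, Y. Odaka, On the K--stability of Fano varieties and anticanonical divisors, Tohoku Math. J. 70 (2018), 511--521.
\bibitem[GZ]{GZ} Q. Guan, X. Zhou, A proof of Demailly's strong openness conjecture, Ann. of Math. 182 (2015), 605--616.
\bibitem[K]{K} F. Kirwan, Cohomology of quotients in symplectic and algebraic geometry, Princeton University Press, 1984.
\bibitem[L]{L} L. Lempert, Modules of square integrable holomorphic germs, in: Analysis meets geometry, Birkh\"auser, 2017, 311--333.
\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c t\u a, Convex bodies associated to linear series, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.
\bibitem[LXZ]{LXZ} Y. Liu, C. Xu, Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K--stability, Ann. of Math. 196 (2022), 507--566.
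\bibitem[OT]{OT} T. Ohsawa, K. Takegoshi, On the extension of $L^2$ holomorphic functions, Math. Z. 195 (1987), 197--204.
\bibitem[S]{S} R. Sjamaar, Holomorphic slices, symplectic reduction and multiplicities of representations, Ann. of Math. 141 (1995), 87--129.
\bibitem[T]{T} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$, Invent. Math. 89 (1987), 225--246.
\bibitem[W]{W} D. Witt Nystr\"om, Transforming metrics on a line bundle to the Okounkov body, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 1111--1161.
\bibitem[Z]{Z} K. Zhang, A quantization proof of the uniform Yau--Tian--Donaldson conjecture, J. Eur. Math. Soc. 26 (2024), 4763--4778.
\end{thebibliography}
\end{document}
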